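\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}

\begin{document}
\title[Affine Fourier restriction in $\R^3$]{End-line affine Fourier restriction for polynomial and analytic surfaces in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the affine restriction conjecture for polynomial graphs in $\R^3$. The extension operator for affine surface measure maps $L^{(p/2)'}$ to $L^p$ for every $p>3$, with a bound that depends only on $p$ and the degree. Nothing is assumed about the curvature. The same estimate holds for compact real analytic surfaces. In particular, Stein's conjecture, including the end-line, holds for analytic hyperbolic surfaces. The main external input is OpenAI's recent propagation theorem for families of lines.
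\end{abstract}

\maketitle

\section{Introduction}

For a smooth function $\phi$ of two variables, put
\[
\Phi(\xi)=(\xi,\phi(\xi)),\qquad H=\det D^2\phi,\qquad d\mu=|H|^{1/4}\,d\xi .
\]
The measure $\mu$ is affine surface measure on the graph of $\phi$. With $e(s)=e^{2\pi is}$, the unweighted and affine extension operators are
\[
Ef(z)=\int e(z\cdot\Phi(\xi))f(\xi)\,d\xi,\qquad \cE f=E(f|H|^{1/4}),\qquad z=(x,t)\in\R^2\times\R .
\]
The affine restriction conjecture predicts that, for graphs of bounded complexity, $\cE$ obeys the bounds expected for the paraboloid, uniformly and however the curvature degenerates. We prove this for polynomials.

\begin{theorem}\label{T:poly}
Let $p>3$. For every real polynomial $\phi$ on $\R^2$ of degree at most $D$,
\begin{equation}\label{E:main}
\|\cE f\|_{L^p(\R^3)}\le C_{D,p}\,\|f\|_{L^{(p/2)'}(\mu)} .
\end{equation}
\end{theorem}

Both conditions on the exponents are necessary already for $\phi=\xi_1\xi_2$. The inequality is affine invariant, so it suffices to prove it for $f$ supported in $Q=[-1,1]^2$ and $\phi$ with bounded coefficients. It is therefore a case of the next theorem.

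\begin{theorem}\label{T:an}
Let $\mathcal A$ be a compact cube and let $\phi(\xi;a)$ be real analytic near $Q\times\mathcal A$. For every $p>3$, inequality \eqref{E:main} holds for $f$ supported in $Q$, with a constant independent of $a\in\mathcal A$.
\end{theorem}

\begin{corollary}\label{C:stein}
Let $\Sigma$ be a compact piece of a real analytic surface in $\R^3$ with nonzero Gaussian curvature. Its extension operator maps $L^q(\Sigma)$ to $L^p(\R^3)$ whenever $p>3$ and $2q'\le p$.
\end{corollary}

For hyperbolic surfaces, Craig and Stovall \cite{CS} proved the corollary for $p>22/7$. Their theorem also covers certain smooth surfaces that are not analytic. Our end-line argument does not treat those, or general $C^\infty$ surfaces.

The proof has two parts. The first is a local estimate at the critical exponent.

\begin{theorem}\label{T:loc}
For each $\eps>0$ there is $k$ such that, if $\|\phi\|_{C^k(Q)}\le1$ and $R\ge1$, then
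\[
\|\cE f\|_{L^3(B_R)}\le C_\eps R^\eps\|f\|_{L^3(Q,\mu)} .
\]
\end{theorem}

The second part removes the loss without leaving the end-line. When $\cE$ is tested on sets $F\subset Q$ and $G\subset\R^3$, the quantity $M=\mu(F)^2|G|$ is affine invariant. An inverse theorem shows that the relevant part of $G$ lies in $M^{O(1)}$ ellipsoids of about the right volume. This lets us replace $R^\eps$ by $M^\eps$, and a loss of $M^\eps$ only moves the exponents along the end-line.

\subsection{Background and motivation}

Sj\"olin \cite{Sj} proved uniform restriction estimates with affine arclength for convex plane curves. For polynomial graphs in $\R^3$, Oberlin \cite{Ob} proved a uniform weak-type estimate at the Stein--Tomas exponent, which gives \eqref{E:main} for $p>4$. Carbery, Kenig and Ziesler \cite{CKZ} reached $p=4$ for homogeneous polynomials. Li \cite{Li} treated all smooth surfaces at $p=4$ with an $\eps$ loss. End-line results with $p<4$ concern special families, such as surfaces of revolution \cite{St1}, the surfaces of \cite{SS}, and the hyperbolic hyperboloid \cite{BOS}.

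For the hyperbolic paraboloid, Lee and Vargas \cite{Le,Va} reached $p>10/3$, and Stovall \cite{St2} obtained the end-line. General hyperbolic surfaces were treated for $p>13/4$ in \cite{BMV,GO}. The method of Wang and Wu \cite{WW} then led to $p>22/7$ off the end-line \cite{DW,GLX}, which is the input to \cite{CS}.

OpenAI recently proved the diagonal extension estimate for positively curved surfaces and all $p>3$ \cite{OA1,OA2}. That proof combines a purely geometric theorem about lines with $L^2$ orthogonality and refined decoupling along chains of wave packets. We use the geometric theorem as a black box, and Section 4 adapts their way of combining these ingredients. The new difficulty is that our packets have many different shapes, and the incidence bounds needed for tubes fail for general families of planks. We show that the shapes matter only when the velocities are concentrated, and that an extremal configuration has no such concentration.

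Our results depend on three statements from recent preprints, which we do not reprove: Theorem \ref{T:geo} from \cite{OA1}, the Kakeya maximal estimate \cite{OA3}, and the bilinear decoupling theorem of \cite{DW}.

\subsection{Outline of paper}
\begin{itemize}
\item Section 2 gives a mixed-norm decoupling inequality for all quadratic phases.
\item Section 3 states the geometric theorem and iterates it over scales.
\item Section 4 bounds a square function of $Ef$ by square functions at a finer scale.
\item Section 5 proves Theorem \ref{T:loc}. Broad--narrow arguments in the style of \cite{BG} produce a first square function, and Section 4 carries it to the finest scale.
\item Section 6 proves the inverse theorem and deduces Theorem \ref{T:an}.
\end{itemize}

\subsection{Notation}
A \emph{box} is a parallelogram $\omega=c_\omega+A_\omega Q$, and its dual is $\omega^*=A_\omega^{-T}Q$. Sets are dilated about their centers. Scales are dyadic.

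In Sections 3--5, everything depends on a parameter $R$ tending to infinity along a sequence, and we pass to subsequences freely. We write $A\la B$ for $A\le R^{o(1)}B$. The set $Y^+$ is a dilate of $Y$ by a factor $R^{o(1)}$, large enough that Schwartz tails outside it are $O(R^{-N})$ for all $N$. The factor may change from line to line. The quantities to be estimated lie between $R^{-C}$ and $R^C$, so we omit these tails, and dyadic pigeonholing costs $R^{o(1)}$. For a parallelepiped $Y$, the function $\chi_Y$ is a Schwartz function adapted to $Y$, at least $1$ on $Y$, with Fourier support in the dual of $Y$.

\section{Decoupling for quadratic phases}

Let $X=L^6_tL^3_x(\R^2\times\R)$. Let $\psi_\omega$ be a standard bump function equal to $1$ on $\frac14\omega$ and supported in $\frac12\omega$. The use of overlapping boxes of all eccentricities follows \cite{GMO,DW}.

\begin{proposition}\label{P:dec}
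Let $q$ be a quadratic form with $|q|\lesssim1$ on $Q$, and let $K\ge2$. There is a family of boxes $\omega\subset CQ$ with
\[
\|A_\omega^{-1}\|\lesssim K,\qquad \sup_Q|q\circ A_\omega|\lesssim K^{-1},\qquad \sum_\omega1_\omega\lesssim\log K,
\]
such that $\|u\|_X^2\le C_\eps K^\eps\sum_\omega\|\psi_\omega(D_x)u\|_X^2$ whenever $\hat u$ is supported within $O(1/K)$ of the graph of $q$ over $2Q$.
\end{proposition}

\begin{proof}
We use two known inequalities. The subscript $\theta$ denotes Fourier projection in $x$.

For $q=\xi_1^2+\xi_2^2$ and squares $\theta$ of side $K^{-1/2}$, or for $q=\xi_1^2$ and strips $\theta$ of that width, Bourgain and Demeter \cite{BD} give
\[
\|u\|_4^2\lesssim_\eps K^\eps\sum_\theta\|u_\theta\|_4^2 .
\]
For $q=\xi_1\xi_2$, suppose that the frequencies of $u_1,u_2$ lie over two squares that are separated by $\sim1$ in both coordinates. Demeter and Wu \cite{DW} give
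\[
\|u_1u_2\|_2\lesssim_\eps K^\eps\prod_{i=1}^2\Big(\sum_\theta\|u_{i,\theta}\|_4^2\Big)^{1/2},
\]
again with squares of side $K^{-1/2}$.

Let $\Pi_\theta$ be a smooth space-time projection to the parallelepiped above $\theta$. The two inequalities are bounds for the map $(u_\theta)\mapsto\sum\Pi_\theta u_\theta$ and for its bilinear version. By Plancherel, the same bounds hold with $L^\infty_tL^2_x$ in place of $L^4$, and $L^\infty_tL^1_x$ in place of $L^2$. Complex interpolation gives them with $X$ and $L^3_tL^{3/2}_x$. This proves the proposition for $\xi_1^2$ and $\xi_1^2+\xi_2^2$.

For $\xi_1\xi_2$, make a Whitney decomposition in each coordinate, stopping when the area reaches $\sim1/K$. This gives $u^2=\sum u_\tau u_{\tau'}$ over $O(\log^2K)$ shapes of dyadic rectangles, where $\tau'$ is one of $O(1)$ nearby translates of $\tau$. Either $|\tau|\sim1/K$, or the two rectangles are non-adjacent in both coordinates. In the first case use H\"older's inequality. In the second, rescale $\tau$ to a unit square and use the bilinear estimate. The triangle inequality in $L^3_tL^{3/2}_x$ proves the claim, the boxes being constant dilates of all dyadic rectangles of area $\sim1/K$.

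In general, rotate so that $q=a\xi_1^2+b\xi_2^2$ with $|b|\le|a|$. If $|a|\le1/K$, one box suffices. Otherwise decouple into strips of width $(\max(|b|,1/K)/|a|)^{1/2}$. If $|b|>1/K$, each strip rescales to $\xi_1^2\pm\xi_2^2$ with $K|b|$ in place of $K$, and we decouple again. Then $\|A_\omega^{-1}\|\lesssim K|ab|^{1/2}\lesssim K$.
\end{proof}

\section{Density of lines at different scales}

Fix $0<\kappa<1/10$. For a centered ellipse $\Theta\subset\R^2$ with semiaxes $w\le L\le1$, put $|\Theta|_\kappa=L^{1+\kappa}w^{1-\kappa}$, so that $|\Theta|\lesssim|\Theta|_\kappa$. Write $t_I$ for the left endpoint of an interval $I$. The following is the geometric propagation theorem of \cite[Section 2]{OA1}.

\begin{theorem}[OpenAI]\label{T:geo}
Let $0<s\le1$ and $q<1+2s-10\kappa$. There is $\delta>0$ such that the following holds for each $D\ge1$, along any sequence of dyadic $M\to\infty$.

Let $(U,V)$ be random in a fixed bounded subset of $\R^2\times\R^2$, let $t\in[0,1)$ be random, and let a label determine $(U,V)$. Suppose that, conditionally on the label and for every dyadic $r\in[1/M,1]$, the law of $t$ charges at most $M^\delta r^{-s}$ dyadic intervals of length $r$, each with probability at most $M^\delta r^s$. Suppose also that
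\[
\PP(U\in u+\Theta,\ V\in y+\Theta)\le\Delta|\Theta|_\kappa
\]
for all $u,y$ and all $\Theta$ with $w\ge M^{-D}$. Then there is a measure $\nu\le\PP$ of mass $M^{-o(1)}$ such that
\[
\nu(t\in J,\ U\in u+\Theta,\ V+t_JU\in y+M^{-1}\Theta)\le M^{-q+o(1)}\Delta|\Theta|_\kappa
\]
for all $u,y$, all dyadic $J$ of length $1/M$, and all $\Theta$ with $w\ge M^{1-D}$.
\end{theorem}

Since the sequence is arbitrary, the $o(1)$ terms are uniform over the laws.

Consider now a random time $t$ and a random line $\ell:\R\to\R^2$ with bounded velocity $U$. A \emph{test at scale $T$} is an event
\[
t\in I,\qquad U\in u+\Theta,\qquad \ell(t_I)\in y+T\Theta,
\]
where $I$ is dyadic of length $T$. A measure $\nu\le\PP$ has \emph{density $\Delta$ at scale $T$} if it gives each such test mass at most $\Delta T^3|\Theta|_\kappa$. It is \emph{large} if its mass is $\ga1$. Constant dilates of $\Theta$ may be used too, at the cost of a constant.

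A string of $l$ numbers with mean $s$ is \emph{$\delta$-regular} if, for each $j\le l$, the sum of its first $j$ terms is within $\delta l$ of $js$.

\begin{lemma}\label{L:reg}
For $\delta>0$ there is an integer $n_0(\delta)$ with the following property. If $n_0$ divides $n$, any $n$ numbers in $[0,1]$ can be cut into strings of a common length $l\ge1/\delta$, divisible by $n/n_0$, all but a fraction $\delta$ of which are $\delta$-regular.
\end{lemma}

\begin{proof}
Let $N=\lceil4/\delta\rceil$, $k=\lceil4\delta^{-4}\rceil$ and $n_0=N^k$. Let $S_i$ be the sequence averaged over $N^i$ equal strings. For normalized counting measure, $\sum_{i<k}\|S_{i+1}-S_i\|_2^2\le1$. So $\|S_{i+1}-S_i\|_1\le\delta^2/2$ for some $i<k$. On all but a fraction $\delta$ of the strings of generation $i$, the mean of $|S_{i+1}-S_i|$ is at most $\delta/2$. Those strings are $\delta$-regular.
\end{proof}

\begin{lemma}\label{L:lines}
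There is an integer $n_1=n_1(\kappa)$ with the following property. Let $n$ be a fixed multiple of $n_1$, let $R^c\le K\le R^C$, and let $I_j$ be the dyadic interval of length $T_j=K^jT_0$ containing $t$. Suppose that $\ell$ and $t$ are independent given a label $\Lambda$. Let $\nu$ be large, with density $\Delta$ at scale $T_n$. Assume that $\nu$-almost everywhere
\[
\PP(I_j\mid\Lambda)\sim K^{-e_j},\qquad 0\le j\le n,
\]
where the $e_j$ are constants and $e_n=0$. Put $\lambda=K^{e_0-n}$.

Then some large $\nu'\le\nu$ has density $\la K^{15\kappa n}\lambda^{-3}\Delta$ at scale $T_0$, for tests whose width exceeds any prescribed negative power of $R$. If $e_j$ drops by at least $\kappa n/n_1$ across each of the $n_1$ equal parts of $[0,n]$, then $\lambda^{-3}$ may be replaced by $\lambda^{-2}$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{T:geo} with $q=1+2s-11\kappa$. The time hypothesis for one $s$ implies it for nearby $s$ with a slightly larger error. By compactness there is $\delta\le\kappa$ such that, for all $s\in[\kappa,1]$, error $4\delta$ yields the conclusion with exponent $1+2s-12\kappa$. Put $n_1=n_0(\delta)$.

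Since $\nu$ is large, we may assume that the increments $e_j-e_{j+1}$ converge to limits in $[0,1]$. Cut these limits into strings by Lemma \ref{L:reg}. We cross the strings from the top down. Consider one of length $l$ and mean $s$, running from level $k$ to level $k-l$.

A test at the lower scale is contained in a test at the upper scale with ellipse $2\Theta$. So the density always grows by at most $CK^{3l}$.

Suppose the string is regular and $s\ge\kappa$. Use the label $(\Lambda,\ell,I_k)$. Discard the labels on which the current measure has conditional mass below half of its total mass. On the remaining labels, it charges $\lesssim K^{e_j-e_k}$ intervals $I_j$, each with conditional probability $\la K^{e_k-e_j}$. By regularity and $l\ge1/\delta$, the time hypothesis holds with $M=K^l$ and error $4\delta$. Apply Theorem \ref{T:geo} separately for each $I_k$ and each square of side $T_k$ containing $\ell(t_{I_k})$. A lower test involves $O(1)$ of these squares. We obtain a large measure whose density has grown by $\la K^{(2-2s+12\kappa)l}$.

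The irregular strings have total length at most $\kappa n$. For $s<\kappa$ we have $3\le3-3s+3\kappa$. Multiplying the factors proves the first claim. Under the extra hypothesis every string has $s\ge\kappa$, which proves the second.
\end{proof}

\section{Passing to a finer square function}

In this section $\phi$ is a polynomial of bounded degree, $F\subset B(0,R^C)$, and all derivatives of $\phi$ of positive order are $O(1)$ on the unit neighborhood of $F$. Let $|f|\le1_F$ and $Z=\R^2\times[-T,T]$, where $T\le R^C$. Define
\[
W_\rho f=\sum_\tau|E(f1_\tau)|^2,
\]
where $\tau$ runs over the dyadic squares of side $\rho$.

\begin{proposition}\label{P:step}
Let $\eps>0$, $R^c\le M\le\rho^{-1/4}$ and $M\rho^{-2}\lesssim T$. There are boxes $\omega$ of diameter $O(\rho)$ and sets $F_\omega\subset F\cap\omega$ with
\[
\sum_\omega1_{F_\omega}\la1,\qquad \sup_\omega\|A_\omega^TD^2\phi\,A_\omega\|\lesssim\rho^2/M,
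\]
for which the following holds. Put $u_\omega=E(f1_{F_\omega})$ and $W=\sum_\omega|u_\omega|^2$. For a dyadic square $S$ of side $\rho$, let $W^S$ be the part of this sum with $\nabla\phi(c_\omega)\in S$. Then
\begin{equation}\label{E:step}
\int_Z(W_\rho f)^{3/2}\la R^\eps\mathcal B,\qquad \mathcal B:=\int_{Z^+}W^{3/2}+M^8\sum_S\int_{Z^+}(W^S)^{3/2}.
\end{equation}
\end{proposition}

The proof occupies this section. Take $\kappa$ small in terms of $\eps$, and put $\delta_1=\kappa/(10n_1)$ and $n=n_1n_0(\delta_1)$. Let $K$ be a power of $4$ with $K^n\sim M$, and put $T_j=K^j\rho^{-2}$.

\subsection{Selecting planks}

We build a tree of boxes with levels $0,\dots,n$. The boxes of level $0$ are the squares $\tau$, with $F_\tau=F\cap\tau$. A child $\omega'$ of $\omega$ has $F_{\omega'}=F_\omega\cap\omega'$. On $C\tau$, the function $\phi$ differs from its second-order Taylor polynomial by $O(\rho^3)=O(1/T_n)$. Let $q_\tau$ be the quadratic part of that polynomial. A box $\omega$ of level $j$ descended from $\tau$, and its children $\omega'$, will satisfy
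\begin{equation}\label{E:tree}
\sup_Q|q_\tau\circ A_\omega|\lesssim1/T_j,\qquad \omega'\subset C\omega,\qquad \omega'^*\subset CK\omega^* .
\end{equation}
The boxes in the proposition are those of level $n$.

A \emph{plank} for $\omega$ is a set
\[
\{(x,t):t\in I,\ x+t\nabla\phi(c_\omega)\in y+\omega^*\},
\]
where $I$ is dyadic of length $T_j$ and $y+\omega^*$ belongs to a fixed tiling. A \emph{block} for $\omega$ is a union of planks of the same form, with $T_{j+1}$ and $K^2\omega^*$ in place of $T_j$ and $\omega^*$. The \emph{mass} of a plank is $m(P)=|P|\sup_P|u_\omega|^2$, and masses add over families.

We use two forms of the uncertainty principle. First,
\begin{equation}\label{E:unc}
m(P)\la\int_{P^+}|u_\omega|^2 .
\end{equation}
Second, $\sup_{P^+}|u_\omega|$ is $\la$ the supremum of $|u_\omega|$ over $R^{o(1)}$ nearby planks with the same time interval as $P$. This holds because evolution for a time $\la T_j$ is convolution with a kernel adapted to a translate of $(\omega^*)^+$.

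Pigeonhole the cubes of side $1/\rho$ meeting $Z$ according to the supremum of $W_\rho f$, and enlarge the chosen cubes by $R^{o(1)}$. This gives a union $G$ of such cubes with
\begin{equation}\label{E:G}
\Big(\int_Z(W_\rho f)^{3/2}\Big)^2\la|G|^{-1}\Big(\int_GW_\rho f\Big)^3 .
\end{equation}
Cut the time interval of each level $0$ plank into intervals of length $\sim1/\rho$. Pigeonhole the fraction of them during which the plank meets $G$. We get a family $\cP_0$ on which this fraction is $\sim\lambda_*$, with
\begin{equation}\label{E:start}
\int_GW_\rho f\la\lambda_*\,m(\cP_0).
\end{equation}

Suppose that $\cP_j$ has been chosen, with cross-sections of area $\sim\alpha_j$. After pigeonholing, each occupied block has $\sim K^{s_j}$ occupied time intervals, and each of these carries $\sim N_j$ planks of $\cP_j$. Put $\lambda_j=K^{s_j-1}$. Fix an occupied block $B$ for $\omega$, and let $\cP_j(B)$ be its planks. We define the children $\omega'$, and for each a family $\cP(B,\omega')$ of planks for $\omega'$. These will meet $B^+$ and have the same time interval as $B$.

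\smallskip
\noindent\textbf{Sparse step: $s_j\le\sqrt\kappa$.} Cut $\omega$ into $K$ translates of $K^{-1/2}\omega$. Let $\cP(B,\omega')$ consist of the planks $P'$ over the time interval of $B$ for which $P'^+$ meets a plank of $\cP_j(B)$. There are $\la N_j':=K^{s_j}N_j$ of them, and $\alpha_{j+1}=K\alpha_j$. At each time the $u_{\omega'}$ are locally orthogonal on translates of $K^{1/2}\omega^*$. Each occupied time interval is a fraction $1/K$ of a child plank. So \eqref{E:unc} gives
\[
m(\cP_j(B))\la\lambda_j\sum_{\omega'}m(\cP(B,\omega')).
\]

\noindent\textbf{Dense step: $s_j>\sqrt\kappa$.} Rescale $\omega$ to $Q$ and take the children from Proposition \ref{P:dec}. That proposition applies to $\chi_{B^+}u_\omega$. The spatial Fourier support of $\chi_{B^+}$ is much smaller than any child, so
\[
\psi_{\omega'}(D_x)(\chi_{B^+}u_\omega)=\psi_{\omega'}(D_x)(\chi_{B^+}u_{\omega'}).
\]
By \eqref{E:unc} and H\"older's inequality,
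\begin{align*}
m(\cP_j(B))&\la(\lambda_jT_{j+1})^{2/3}(N_j\alpha_j)^{1/3}\sum_{\omega'}\|\chi_{B^+}u_{\omega'}\|_X^2\\
&\la\lambda_j^{2/3}(N_j\alpha_j)^{1/3}T_{j+1}\sum_{\omega'}\Big(\sum_{P'}|\omega'^*|\sup_{P'}|u_{\omega'}|^3\Big)^{2/3}.
\end{align*}
Here $P'$ runs over the planks for $\omega'$ that meet $B^+$ and have the time interval of $B$. Let $\cP(B,\omega')$ be a dominant class of planks with comparable suprema. Over all $(B,\omega')$, pigeonhole its cardinality $N_j'$ and the area $\alpha_{j+1}$ of $\omega'^*$. For the retained pairs, the last bracket raised to the power $2/3$ is
\[
\la(N_j'\alpha_{j+1})^{-1/3}\,T_{j+1}^{-1}\,m(\cP(B,\omega')).
\]

\smallskip
In both cases let $\cP_{j+1}$ be the union of the retained families. A plank $P'$ occurs for $\la1$ blocks, and we fix one of them, $B(P')$. Put
\[
d_j=\frac{N_j\alpha_j}{N_j'\alpha_{j+1}},\qquad
\theta_j=\begin{cases}\lambda_j&\text{at a sparse step},\\ \lambda_j^{2/3}d_j^{1/3}&\text{at a dense step}.\end{cases}
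\]
At a sparse step $d_j=K^{-1-s_j}$, and always $N_j\le K^4$. Hence
\begin{equation}\label{E:theta}
m(\cP_j)\la\theta_j\,m(\cP_{j+1}),\qquad \theta_j^3\le K^{2\sqrt\kappa}\lambda_j^2d_j,\qquad \theta_j^3\lesssim K^4 .
\end{equation}

\subsection{A random chain of planks}

Put $\cM=\sum_{P\in\cP_n}\int_{P^+}|u_\omega|^2$, so that $m(\cP_n)\la\cM$. By Chebyshev's inequality there is
\begin{equation}\label{E:D}
\cD\la(\mathcal B/\cM)^2
\end{equation}
such that half of $\cM$ survives when each integral is restricted to the points where
\begin{equation}\label{E:cut}
W\le\cD,\qquad W^S\le M^{-16}\cD,
\end{equation}
with $S$ the square containing $\nabla\phi(c_\omega)$.

Choose $P_n\in\cP_n$ with probability proportional to its restricted integral. Given $P_{j+1}$, choose uniformly an occupied time interval $I_j$ of $B(P_{j+1})$, and then choose uniformly one of its planks $P_j\in\cP_j$. Let $\omega_j$ be the box of $P_j$, and let $I_n$ be the time interval of $P_n$. Put $U=-\nabla\phi(c_{\omega_n})$. Given the chain, choose independent lines $\ell_j$ of velocity $U$, with $\ell_j(t_{I_j})$ uniform in the cross-section of $P_j$.

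By \eqref{E:tree}, $T_j(U+\nabla\phi(c_{\omega_j}))\in C\omega_j^*$. Also $P_{j+1}$ meets the enlarged block of $P_j$. So for $i<k$ the constant vector $\ell_i-\ell_k$ satisfies
\begin{equation}\label{E:shift}
\ell_i-\ell_k\in K^3\omega_k^* .
\end{equation}
The plank $P_k$ determines $\omega_j$ for $j\le k$. Given these boxes and $P_j$, there are $\la N_j'$ possibilities for $P_{j+1}$. Counting chains gives
\begin{equation}\label{E:spread}
\PP(P_i=P\mid P_n,\dots,P_k)\la\prod_{i\le j<k}\frac{N_j'}{K^{s_j}N_j}\sim\frac{|P|}{|P_k|}\prod_{i\le j<k}(\lambda_jd_j)^{-1}.
\end{equation}

A measure $\nu\le\PP$ on chains has \emph{density $\Delta$ at level $j$} if, after sampling $\ell_j$, the pair $(\ell_j,I_j)$ has density $\Delta$ at scale $T_j$.

\subsection{Short and long tests}

Call a test \emph{short} if the major semiaxis of $\Theta$ is less than $\rho M^3$, and \emph{long} otherwise. All the sets $K^3\omega_k^*/T_i$ lie in the disc of radius $\rho M^3$.

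Short tests are harmless at every level. If $\ell_j$ lies in a given short test, then $P_n$ belongs to one of $O(M^6)$ squares $S$, and $P_n^+$ lies in a fixed tube of volume $\la T_n^3(\rho M^3)^2\sim M^9\rho^{-4}$. By \eqref{E:cut} this has probability $\la\rho^{-4}\cD/\cM$. Given the chain, $\ell_j$ lies in the test with probability at most $|T_j\Theta|/|\omega_j^*|\lesssim\rho^4T_j^3|\Theta|$. Thus
\begin{equation}\label{E:short}
\PP(\ell_j\text{ lies in a given short test})\la(\cD/\cM)\,T_j^3|\Theta|_\kappa .
\end{equation}

For a long test, only one number about the shape of a plank matters. Let $Y$ be one of the sets $K^3\omega_k^*/T_i$. Let $g\ge1$ be the least power of $2$ such that $gw$ is at least the half-width of $Y$ along the minor axis of $\Theta$. Let $\Theta_g$ be a large constant dilate of $\Theta$ with that axis stretched by $g$. There are $O(\log R)$ possible values of $g$, and
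\begin{equation}\label{E:thick}
2\Theta+Y\subset\Theta_g,\qquad |\Theta_g|_\kappa\lesssim g|\Theta|_\kappa,\qquad |(y+\Theta)\cap Y|\lesssim|Y|/g .
\end{equation}

\begin{lemma}\label{L:run}
\emph{(a)} The law $\PP$ has density $\la K^3\cD/\cM$ at level $n$.

Now let $i<k$ and $l=k-i$, and let $\nu$ be large with density $\Delta$ at level $k$.

\emph{(b)} On long tests, $\nu$ has density $\la K^{3l+3}\Delta$ at level $i$.

\emph{(c)} Suppose that $n_1$ divides $l$, and that $(s_j)_{i\le j<k}$ is $\delta_1$-regular with mean at least $2\kappa$. Then some large $\nu''\le\nu$ has, on long tests at level $i$, density
\[
\la K^{15\kappa l+6}\,\Delta\prod_{i\le j<k}(\lambda_j^2d_j)^{-1}.
\]
\end{lemma}

\begin{proof}
(a) By \eqref{E:short} we need only consider a long test. Take $Y=K^3\omega_n^*/T_n$ and fix $g$. The sets $P_n^+$ from which the test can be reached lie in a region of volume $\la T_n^3|\Theta_g|$. By \eqref{E:cut} their total probability is $\la(\cD/\cM)T_n^3g|\Theta|$. Given $P_n$, the line lies in the test with probability $\lesssim K^3/g$. Sum over $g$.

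(b) Take $Y=K^3\omega_i^*/T_i$ and fix $g$. By \eqref{E:tree}, $K^3\omega_k^*/T_k\subset CY$. If a chain allows $\ell_i$ to lie in the test, then by \eqref{E:shift} its line $\ell_k$ surely lies in a fixed test at scale $T_k$ with ellipse $C\Theta_g$. Such chains have measure $\lesssim\Delta T_k^3g|\Theta|_\kappa$. Given the chain, $\ell_i$ lies in the test with probability $\lesssim K^3/g$. Sum over $g$.

(c) Use the label $\Lambda=(P_n,\dots,P_k)$. Pigeonhole so that $\PP(I_j\mid\Lambda)\sim K^{-e_j}$ on the support of $\nu$, for $i\le j\le k$. Given $P_{j+1}$, each value of $I_j$ has probability $\lesssim K^{-s_j}$. Therefore $e_j-e_{j+1}\ge s_j-o(1)$. In particular
\[
\lambda:=K^{e_i-l}\ga\prod_j\lambda_j .
\]
By regularity, the $s_j$ sum to at least $1.5\kappa l/n_1$ on each of the $n_1$ equal parts of the string. So the second conclusion of Lemma \ref{L:lines} applies to the line $\ell_k$. It gives a large measure $\nu'$ on pairs (chain, $\ell_k$) with density $\Delta'\la K^{15\kappa l}\lambda^{-2}\Delta$ at scale $T_i$.

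Keep the values of $(\Lambda,I_i)$ for which $\nu'(\Lambda,I_i)\ge\frac12\|\nu'\|\,\PP(\Lambda,I_i)$. Let $\nu''$ be the marginal on chains of what is kept. It is large. For a kept pair,
\[
\PP(\Lambda)\la K^l\lambda\,\nu'(\Lambda,I_i).
\]

Fix a long test with time interval $I$. Take $Y=K^3\omega_k^*/T_i$ and fix $g$. Consider the labels with this $g$ for which $(\Lambda,I)$ is kept and $\ell_i$ can lie in the test. For these labels, by \eqref{E:shift}, the line $\ell_k$ lies in the corresponding test with ellipse $C\Theta_g$ whenever $I_i=I$. So their total probability is
\[
\la K^l\lambda\,\Delta'\,T_i^3\,g|\Theta|_\kappa .
\]
Given such a label, \eqref{E:shift}, \eqref{E:spread} and \eqref{E:thick} bound the probability that $(\ell_i,I_i)$ lies in the test by
\[
\la K^{6-l}g^{-1}\prod_j(\lambda_jd_j)^{-1}.
\]
Multiply the two bounds, use $\lambda\ga\prod\lambda_j$, and sum over $g$.
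\end{proof}

\subsection{The proof of Proposition \ref{P:step}}

Summing \eqref{E:spread} over the possible $P$, which lie in the $CK^3$ spatial dilate of $P_k$, shows that $\prod\lambda_jd_j\la K^6$. So the factors in Lemma \ref{L:run} are all $\ga1$, and by \eqref{E:short} the resulting density bounds hold for short tests too. We may therefore iterate the lemma.

Cut $(s_j)$ into strings by Lemma \ref{L:reg} with parameter $\delta_1$. Their length $l$ is a multiple of $n_1$ and is at least $1/\kappa$. For each string we bound the product of $\prod\theta_j^3$ and the growth of the density, using \eqref{E:theta}.
\begin{itemize}
\item For a regular string with mean at least $2\kappa$, part (c) gives $K^{C\sqrt\kappa\,l}$.
\item A string with mean below $2\kappa$ has at most $2\sqrt\kappa\,l$ dense steps. At its other steps $\theta_j\le K^{\sqrt\kappa-1}$. Part (b) gives $K^{C\sqrt\kappa\,l}$.
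\item For the remaining strings part (b) gives $K^{Cl}$. Their total length is at most $\kappa n$.
\end{itemize}
We obtain a large measure with density
\[
\Delta_0\la R^{C\sqrt\kappa}(\cD/\cM)\prod_j\theta_j^{-3}
\]
at level $0$.

Now choose $t$ uniformly in the intervals of length $\sim1/\rho$ during which $P_0$ meets $G$. Pigeonhole as before, and apply the first conclusion of Lemma \ref{L:lines} to $\ell_0$, with the chain as label and $n_1$ steps from scale $\rho^{-2}$ to scale $\sim1/\rho$. We get a large measure with density $\la R^{C\kappa}\lambda_*^{-3}\Delta_0$ at that scale. Its support is covered by $O(\rho^3|G|)$ tests in which $\Theta$ is the unit disc. Hence
\[
|G|\ga R^{-C\sqrt\kappa}\,\lambda_*^3\,(\cM/\cD)\prod_j\theta_j^3 .
\]
By \eqref{E:start} and \eqref{E:theta}, $\int_GW_\rho f\la\lambda_*\cM\prod\theta_j$. Now \eqref{E:G} and \eqref{E:D} give
\[
\Big(\int_Z(W_\rho f)^{3/2}\Big)^2\la R^{C\sqrt\kappa}\cM^2\cD\la R^{C\sqrt\kappa}\mathcal B^2 .
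\]
This proves \eqref{E:step}. \qed

\section{The local estimate}

For $F\subset Q$ put
\[
\cI(F)=\sup_{|f|\le1_F}\int_{|t|\le R}|Ef|^3 .
\]

\begin{proposition}\label{P:loc}
Let $\phi$ be a polynomial of degree at most $D$ with bounded coefficients. If $\sigma\ge R^{-6}$ and $|H|\sim\sigma$ on $F\subset Q$, then $\cI(F)\lesssim_{D,\eps}R^\eps\sigma^{-1/2}|F|$.
\end{proposition}

This implies Theorem \ref{T:loc}. The set where $|H|\le R^{-6}$ is handled by H\"older's inequality. Cut $Q$ into squares of side $R^{-\eps}$. If $k$ is large, $\phi$ agrees on each with a Taylor polynomial up to $O(R^{-20})$ in $C^2$, and this error is negligible. Finally, decompose $|H|$ and $|f|$ into $O(\log R)$ dyadic ranges, the extreme values of $|f|$ being negligible in $L^1$.

\subsection{An extremal set}

Suppose that Proposition \ref{P:loc} fails by a factor $R^{2\gamma}$ along a sequence $R\to\infty$, where $0<\gamma<1$. Put $\eps_0=\gamma/10$. As in Wolff's two-ends reduction, choose a set $F\subset Q\cap\{|H|\sim\sigma\}$ and an ellipse $V\supset\nabla\phi(F)$ that maximize
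\[
\frac{\cI(F)}{|F|\,|V|^{\eps_0}}
\]
up to a constant factor. The supremum is finite, since $\cI(F)\lesssim R|F|^2$ and, by B\'ezout's theorem, $|V|\gtrsim\sigma|F|$. The same bounds force $|F|\gtrsim R^{-2}$ and $|V|\gtrsim R^{-8}$. We may take $V$ of bounded diameter. It follows that $\cI:=\cI(F)\ge R^\gamma\sigma^{-1/2}|F|$.

The ratio $\cI/(\sigma^{-1/2}|F|)$ is unchanged by affine changes of $\xi$ and by adding affine functions to $\phi$. It is also unchanged when $\phi$ and the time interval are scaled reciprocally. So we may assume that $V$ is the unit disc.

We next pass to a subset of $F$, still called $F$, with $\cI(F)\ga\cI$. First pigeonhole so that $\eta\le|D^2\phi|\le2\eta$ on $F$, in the Hilbert--Schmidt norm. Let $\Gamma$ be the boundary of
\[
\{|\nabla\phi|<2,\ \eta/2<|D^2\phi|<4\eta\}.
\]
This is a semialgebraic set of bounded complexity and dimension at most one. Pigeonhole the distance from $\xi\in F$ to $\Gamma$, which lies between $R^{-C}$ and $R^C$. Replacing $\phi(\xi)$ by $r^{-1}\phi(r\xi)$, we make this distance lie in $[10,20]$.

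We keep the names $\sigma,\eta,\cI$ for the rescaled quantities, and write $Z=\R^2\times[-T,T]$ for the rescaled slab. Since $\phi$ is a polynomial, $\eta\lesssim1$, and on any bounded neighborhood of $F$
\[
|\nabla\phi|\lesssim1,\qquad |D^j\phi|\lesssim\eta\quad(j\ge2).
\]
Also $\sigma|F|\lesssim1$, so
\begin{equation}\label{E:big}
\cI\ge R^\gamma\sigma^{-1/2}|F|\gtrsim R^\gamma|F|^{3/2}.
\end{equation}

Extremality is used only through the following lemma.

\begin{lemma}\label{L:narrow}
Let $|f|\le1_F$, and let $F_i\subset F$ satisfy $\sum1_{F_i}\la1$. Group the indices into classes $\alpha$, and suppose that $\nabla\phi$ maps the sets of each class into a strip of width $O(w)$. Then
\[
\sum_\alpha\int_{Z^+}\Big(\sum_{i\in\alpha}|E(f1_{F_i})|^2\Big)^{3/2}\la w^{\eps_0}\cI .
\]
\end{lemma}

\begin{proof}
Let $F_\alpha$ be the union of the sets in the class $\alpha$. By random signs and translation in time, its term is $\la\cI(F_\alpha)$. The set $\nabla\phi(F_\alpha)$ lies in an ellipse of area $O(w)$. Apply extremality and sum over $\alpha$.
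\end{proof}

Define
\[
\cS(\rho)=\sup_{|f|\le1_F}\int_{|t|\le\max(T,1/\rho)}(W_\rho f)^{3/2}.
\]
We will show that $\cS(\rho)\ga\cI$ first for $\rho=1$, then for some $\rho=R^{-\beta}$, and finally for $\rho\sim T^{-1/2}$. The last of these will contradict \eqref{E:big}.

\subsection{Transversality}

Two sets $A,A'\subset F$ are \emph{$L$-transverse at scale $\rho$} if the $C\rho$-neighborhoods of $\Phi(A)-\Phi(A)$ and $\Phi(A')-\Phi(A')$ meet only inside $B(0,L\rho)$.

\begin{lemma}\label{L:bil}
Let $u_i=E(f1_{A_i})$ and $u_j'=E(f1_{A_j'})$, where every pair $A_i,A_j'$ is $L$-transverse at scale $\rho$. For any cube $B$ of side $1/\rho$,
\[
\int_B\min\Big(\sum|u_i|^2,\sum|u_j'|^2\Big)^{3/2}\lesssim L^3|B|^{-1/2}\Big(\sum\|\chi_Bu_i\|_2^2+\sum\|\chi_Bu_j'\|_2^2\Big)^{3/2}.
\]
\end{lemma}

\begin{proof}
The Fourier supports of $|\chi_Bu_i|^2$ and $|\chi_Bu_j'|^2$ meet in a set of measure $O(L^3/|B|)$. By Plancherel, the integral of their product is $\lesssim L^3|B|^{-1}\|\chi_Bu_i\|_2^2\|\chi_Bu_j'\|_2^2$. Sum over $i,j$ and use H\"older's inequality.
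\end{proof}

We apply this in two situations. In the first, the sets are independent of $B$ and have overlap $\la1$. In the second, they are disjoint unions of squares of side $\rho$, intersected with $F$. In both, local orthogonality (with random signs in the first) shows that the right sides sum to $\la L^3\cS(\rho)$ over the cubes meeting $Z$.

The next lemma is the induction on scales of \cite{BCT}. We use Guth's form \cite{Gu} of the multilinear Kakeya inequality: for three weighted families of tubes $P$ of radius $r$, whose directions always have determinant at least $\vartheta$,
\[
\int\prod_{i=1}^3\Big(\sum_Pc_P1_P\Big)^{1/2}\lesssim\vartheta^{-1/2}r^3\prod_{i=1}^3\Big(\sum_Pc_P\Big)^{1/2}.
\]

\begin{lemma}\label{L:tri}
Let $\rho\sim R^{-\beta}$ with $0<\beta<1$, and let $|f_i|\le1_F$ for $i=1,2,3$. Suppose that any three points within $C\rho$ of the respective sets $\nabla\phi(\operatorname{supp}f_i)$ span a triangle of area $\gtrsim\rho^2$. Then, summing over the cubes of side $1/\rho$ that meet $Z$,
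\[
\sum_B|B|\prod_{i=1}^3\sup_B(W_\rho f_i)^{1/2}\la R^{C\beta\log(2/\beta)}|F|^{3/2}.
\]
\end{lemma}

\begin{proof}
Let $r\le\rho$ and let $B'$ be a cube of side $r^{-2}$. Each term of $W_rf_i$ is essentially constant on tubes of radius $1/r$ and length $r^{-2}$. By multilinear Kakeya, the sum at scale $r$ over the cubes inside $B'$ is
\[
\la\rho^{-1}|B'|\prod_i\Big(|B'|^{-1}\int_{B'^+}W_rf_i\Big)^{1/2}.
\]
Local orthogonality replaces $W_r$ here by $W_{r^2}$. So passing from $r$ to $r^2$ costs $\la\rho^{-1}$. After $O(\log(2/\beta))$ steps we have $1/r\ge T$. At that scale the sum is $\la r^{3/2}\prod_i(r^{-1}\|f_i\|_2^2)^{1/2}\le|F|^{3/2}$, by Plancherel in $x$.
\end{proof}

\subsection{Reaching a small scale}

\begin{lemma}\label{L:unit}
We have $\cS(1)\ga\cI$.
\end{lemma}

\begin{proof}
Let $K=R^\delta$, with $\delta>0$ arbitrary. Let $\Gamma'$ be the part of $\Gamma$ where all derivatives of $\phi$ of positive order are at most a large constant. Then $F$ lies within distance $20$ of $\Gamma'$. These derivatives and the components of the unit tangent are bounded and piecewise monotone on $\Gamma'$, with $O(1)$ pieces. So $\Gamma'$ splits into $O(K)$ points and arcs, on each of which they all vary by at most $1/K$. Assign each point of $F$ to a nearest piece.

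The pieces of length less than $1$ receive a set $F_0$ covered by $O(K)$ unit squares. Thus $\cI(F_0)\lesssim K^C\cS(1)$.

Consider a longer arc, with tangent $v+O(1/K)$. Comparing two of its points at unit arclength apart shows that $\phi(\xi+v)-\phi(\xi)$ is constant up to $O(1/K)$ on discs of bounded radius about the arc. On polynomials, $\partial_v$ is a fixed polynomial in the difference operator, without constant term. Hence there is a number $c$ with
\[
\partial_v\phi=c+O(1/K)
\]
within distance $20$ of the arc. The set $A$ assigned to the arc therefore has its gradients in a strip of width $O(1/K)$. Moreover, every element of $\Phi(A)-\Phi(A)$ has the form $s((v,c)+O(1/K))+O(1)$ with $s\in\R$.

Group the arcs into classes $\alpha$ according to $\pm(v,c)$, at resolution $1/K$. Arcs in classes more than $C/K$ apart are $O(K)$-transverse at scale $1$. Let $u_\alpha$ be the part of $Ef$ coming from the class $\alpha$. Pointwise,
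\begin{equation}\label{E:bn}
\Big|\sum_\alpha u_\alpha\Big|\lesssim\max_\alpha|u_\alpha|+K^C\max_{\alpha,\alpha'\text{ apart}}\min(|u_\alpha|,|u_{\alpha'}|).
\end{equation}
Lemmas \ref{L:narrow} and \ref{L:bil} give $\cI\la K^{-\eps_0}\cI+K^C\cS(1)$. Absorb the first term and let $\delta\to0$.
\end{proof}

Trivially $\cS(1)\lesssim\max(T,1)|F|^{3/2}$, so \eqref{E:big} forces $T\ge R^{\gamma/2}$. Below, $\beta>0$ is small enough that $\beta\le\gamma/10$ and every factor $R^{C\beta\log(2/\beta)}$ that occurs is at most $R^{\gamma/2}$.

\begin{lemma}\label{L:small}
We have $\eta\ga1$, and $\cS(\rho)\ga\cI$ for $\rho\sim R^{-\beta}$.
\end{lemma}

\begin{proof}
Fix $f$ nearly attaining $\cS(1)$. Write $U[A]=(W_1(f1_A))^{1/2}$, which is subadditive over disjoint sets $A$.

\emph{The lower bound for $\eta$.} Suppose that $\eta\le\rho\sim R^{-\beta}$ along a subsequence, for some small $\beta$. The gradients of each unit square meeting $F$ lie within $O(\rho)$ of a point of $\nabla\phi(\Gamma)$. That set is a union of $O(1)$ points and arcs, each arc being, after rotation, the graph of a convex function with slope at most $1$. Cut each arc into consecutive pieces whose maximal vertical distance from their chord is $\rho^{1/2}$, the last piece possibly being flatter. There are $O(\rho^{-1/2})$ pieces, and each lies in a strip of width $\rho^{1/2}$.

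Take points on three pairwise non-adjacent pieces of one arc, with horizontal gaps $a,b$. By convexity, the slopes of the two consecutive chords differ by at least $\rho^{1/2}(a^{-1}+b^{-1})$. So the middle point lies at least $\rho^{1/2}$ below the long chord, and Lemma \ref{L:tri} applies to these three pieces.

Assign the unit squares to the pieces, giving sets $A_\alpha$. Pointwise, $U[F]$ is at most $C\max U[A_\alpha]$ plus $\rho^{-C}$ times the largest geometric mean over such triples. Since $W_1\le\rho^{-2}W_\rho$, Lemmas \ref{L:narrow} and \ref{L:tri} give
\[
\cS(1)\la\rho^{\eps_0/2}\cI+R^{\gamma/2}|F|^{3/2}.
\]
This contradicts Lemma \ref{L:unit} and \eqref{E:big}. Hence $\eta\ga1$.

\emph{Broad cubes.} Let $B$ be a cube of side $1/\rho$. For each dyadic square $S$ of side $\rho$, let $a_S$ be the supremum on $B$ of the part of $W_\rho f$ with $\nabla\phi(c_\tau)\in S$. Call $S$, and the corresponding squares $\tau$, \emph{significant} if $a_S\ge\rho^{10}\max_{S'}a_{S'}$. By Cauchy--Schwarz, any union of insignificant squares contributes $O(\sup_BW_\rho f)$ to $U^2$ on $B$. These contributions sum to $\la\cS(\rho)$.

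Call $B$ \emph{broad} if the centers of three significant $S$ form a triangle of width at least $C'\rho$, with $C'$ large. By Lemma \ref{L:tri}, the broad cubes contribute $\la R^{\gamma/2}|F|^{3/2}$ to $\int U[F]^3$.

\emph{The other cubes.} For each remaining cube there are a unit vector $v$ and a number $c$ such that
\begin{equation}\label{E:plane}
\partial_v\phi=c+O(\rho)\quad\text{on all significant }\tau .
\end{equation}
Let $K=R^\delta$ with $\delta<\beta/10$, and call a dyadic square $b$ of side $\sim K^{-6}$ meeting $F$ a \emph{cell}. A cell is \emph{null} for $(v,c)$ if at its center
\[
|\partial_v\phi-c|\le K^{-3},\qquad|\partial_v^2\phi|\le K^{-3}.
\]
Partition the pairs $(v,c)$ into classes $\alpha$ of diameter $\sim1/K$. Let $F_\alpha$ be the union of the cells that are null for some pair in $\alpha$. Its gradients lie in a strip of width $O(1/K)$. Since $\eta\ge1/K$, the directions for which a given cell is null lie in $O(1)$ arcs of length $O(1/K)$. So the sets $F_\alpha$ have bounded overlap.

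Also group the cells into sets $F^a$ according to their gradient, at resolution $1/K$. Let $\alpha$ be the class of the pair in \eqref{E:plane}. As in \eqref{E:bn}, on $B$ we have
\begin{align*}
U[F]\lesssim{}&U[F_\alpha]+\max_a\big(U[F^a]+U[F^a\cap F_\alpha]\big)\\
&+K^C\max_{a,a'\text{ apart}}\min\big(U[F^a\setminus F_\alpha],U[F^{a'}\setminus F_\alpha]\big).
\end{align*}
By Lemma \ref{L:narrow}, the first line contributes $\la K^{-\eps_0}\cI$ in total.

In the second line, remove the insignificant squares and split the rest into cells, at a cost $K^C$. Rotate so that $v=(1,0)$, and subtract $c\xi_1$ from $\phi$. Let $\xi,\xi+h$ be significant points in one cell $b\not\subset F_\alpha$. The cell is not null, so $|\partial_1^2\phi|\gtrsim K^{-3}$ on $b$. Then \eqref{E:plane} gives $|h_1|\lesssim K^3(|h_2|+\rho)$. Since $\nabla\phi$ varies by $O(K^{-6})$ on $b$, it follows that
\[
\phi(\xi+h)-\phi(\xi)=\big(\partial_2\phi(c_b)+O(K^{-3})\big)h_2+O(\rho).
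\]
For such cells in $F^a$ and $F^{a'}$, the values of $\partial_2\phi$ differ by $\gtrsim1/K$. So two differences that agree up to $O(\rho)$ have $|h_2|\lesssim K\rho$ and $|h_1|\lesssim K^4\rho$. The significant parts of the two cells are thus $O(K^4)$-transverse at scale $\rho$, and Lemma \ref{L:bil} applies.

Altogether,
\[
\cS(1)\la K^{-\eps_0}\cI+R^{\gamma/2}|F|^{3/2}+K^C\cS(\rho).
\]
Use Lemma \ref{L:unit} and \eqref{E:big}, and let $\delta\to0$.
\end{proof}

\subsection{The proof of Proposition \ref{P:loc}}

Suppose that $\rho\lesssim R^{-\beta}$ and $\cS(\rho)\ga\cI$. Let $R^c\le M\le R^{\beta\eps_0/16}$ and $M\rho^{-2}\lesssim T$. We claim that
\begin{equation}\label{E:next}
\cS(\rho')\ga\cI\qquad\text{for }\rho'\sim\rho M^{-1/2}.
\end{equation}

Apply Proposition \ref{P:step}. By Lemma \ref{L:narrow}, the second term of $\mathcal B$ is $\la M^8\rho^{\eps_0}\cI\lesssim R^{-\beta\eps_0/2}\cI$.

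For the first term, note that $|D^2\phi|\ga1$ on each box $\omega$. The bound on $A_\omega^TD^2\phi\,A_\omega$ therefore shows that $\omega$ has width $\la\rho'$. Let $v$ be its long direction and put $c=\partial_v\phi(c_\omega)$. Then $\Phi(\omega)-\Phi(\omega)$ lies within $\la\rho'$ of the line $\R(v,c)$.

Group the boxes according to $\pm(v,c)$ at resolution $1/K$, where $K=R^{2\eps/\eps_0}\le1/\rho$. Each class has its gradients in a strip of width $O(1/K)$. Boxes in classes that are apart are $KR^{o(1)}$-transverse at scale $\rho'$. The analogue of \eqref{E:bn} for $W$, with Lemmas \ref{L:narrow} and \ref{L:bil}, now gives
\[
\cI\la R^\eps\big(R^{-2\eps}\cI+R^{-\beta\eps_0/2}\cI+K^C\cS(\rho')\big).
\]
Letting $\eps\to0$ proves \eqref{E:next}.

Take $M=(TR^{-2\beta})^{1/k}$ with $k$ large and fixed. By Lemma \ref{L:small} and $k$ uses of \eqref{E:next}, we have $\cS(\rho)\ga\cI$ for $\rho\sim T^{-1/2}$.

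The Kakeya maximal theorem \cite[Theorem 1.1]{OA3} says that the maximal average over unit tubes of radius $\rho$ in a given direction maps $L^3(\R^3)$ to $L^3(S^2)$ with norm $O_\eps(\rho^{-\eps})$. For $w\ge0$, let $\mathcal Kw(y)$ be the maximal average of $w$ over tubes of length $CT$, radius $C/\rho$ and direction $(-y,1)$. After rescaling, $\|\mathcal Kw\|_{L^3(|y|\le1)}\la T^{-1}\|w\|_3$.

The planks for a square $\tau$ that meet $Z$ have total mass $\la T|F\cap\tau|$. Changing variables by $y=\nabla\phi(\xi)$, we get
\[
\int_Zw\,W_\rho f\la T\int_F\mathcal Kw(\nabla\phi(\xi))\,d\xi\la|F|^{2/3}\sigma^{-1/3}\|w\|_3 .
\]
By duality $\cS(\rho)\la\sigma^{-1/2}|F|$. This contradicts \eqref{E:big}. \qed

\section{Restriction on the end-line}

We now prove Theorem \ref{T:an}. After subdividing $Q$, we may assume that $\phi$ is analytic near $[-5,5]^2\times\mathcal A$. We identify $\mu|_Q$ with its lift to the graph, and write $\hat g(\zeta)=\int g(z)e(z\cdot\zeta)\,dz$. All constants are uniform in $a\in\mathcal A$.

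\begin{proposition}\label{P:rwt}
Let $|f|\le1_F$ and $|g|\le1_G$. Put $m=\mu(F)$ and $M=m^2|G|$. If $M\ge2$, then for every $\eps>0$
\[
\Big|\int f\hat g\,d\mu\Big|\lesssim_\eps M^\eps m^{1/3}|G|^{2/3}.
\]
\end{proposition}

The right side equals $M^{\eps-1/3}m|G|$. With $\eps=\frac13-\frac1p$ it is $m^{1-2/p}|G|^{1-1/p}$. For $M<2$ the trivial bound $m|G|$ gives the same estimate. Thus $\cE$ is of restricted weak type $((p/2)',p)$ for every $p>3$. Since $(p/2)'<p$, Marcinkiewicz interpolation gives Theorem \ref{T:an}.

\subsection{Consequences of analyticity}

We use two facts from o-minimal geometry. First, the members of a family definable in $\R_{\rm an,exp}$, in particular of a globally subanalytic family, have boundedly many connected components. Likewise, the functions of one variable in such a family have boundedly many intervals of monotonicity \cite{DM}. Second, the volumes of the members of a globally subanalytic family form a function definable in $\R_{\rm an,exp}$ \cite{CLR}. The $\mu$-measure of a set is such a volume, namely that of the region under the graph of $|H|^{1/4}$. The first fact bounds the multiplicity in each change of variables below.

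Define the affine conormal $\mathbf n=|H|^{-1/4}(-\nabla\phi,1)$, and let $\pi$ be projection to the $\xi$-plane.

\begin{lemma}\label{L:tame}
\emph{(a)} For a convex body $B\subset\R^3$,
\[
\mu(B)\lesssim|B|^{1/2}\big(|\Phi^{-1}(B)\cap Q|/|\pi B|\big)^{3/16}\le|B|^{1/2}.
\]

\emph{(b)} For a centered ellipsoid $B$ and $0<\delta<1$, the set of $\zeta$ with $\mu(\zeta+B)\ge\delta|B|^{1/2}$ is covered by $O(1)$ translates of $C\delta^{-4}B$.

\emph{(c)} For a centered convex set $\Pi$, we have $\mu\{\mathbf n\in\Pi\}\lesssim|\Pi|$.

\emph{(d)} For $A$ in a fixed globally subanalytic family,
\[
\Big|\int_Ae(z\cdot\zeta)\,d\mu(\zeta)\Big|\lesssim\sup_s\mu\big(A\cap\{|z\cdot\zeta-s|\le1\}\big).
\]

\emph{(e)} There is $k_0$ with the following property. Let $\omega\subset[-5,5]^2$ be a box, let $l$ be affine, and put $\psi(y)=\phi(c_\omega+A_\omega y)-l(y)$. For all $Y\subset Q$ and all $k$,
\[
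\|\psi\|_{C^k(Q)}\le C_k|Y|^{-k_0}\sup_Y|\psi| .
\]
\end{lemma}

\begin{proof}
An affine map with determinant $J$ multiplies affine surface measure by $|J|^{1/2}$. In (a) and (b) we may thus take $B$ to be the unit ball, using a map that preserves the vertical direction. Let $dS$ be area and $\mathsf k$ the Gaussian curvature, so that $d\mu=|\mathsf k|^{1/4}dS$ and
\[
\mu(A)\le S(A)^{3/4}\Big(\int_A|\mathsf k|\,dS\Big)^{1/4}.
\]
Bounded multiplicity gives $S(B)\lesssim1$ and $\int|\mathsf k|\,dS\lesssim1$.

For (a), put $\vartheta=|\Phi^{-1}(B)\cap Q|$. The set where the unit normal has vertical component below $\vartheta^{3/4}$ has total curvature $O(\vartheta^{3/4})$. The rest of the surface in $B$ has area at most $\vartheta^{1/4}$. Both parts have affine measure $O(\vartheta^{3/16})$.

For (b), each translate in question carries total curvature $\gtrsim\delta^4$. So the set is covered by $O(\delta^{-4})$ balls of radius $2$. It also has $O(1)$ components.

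For (c), the map $(\xi,r)\mapsto r(-\nabla\phi(\xi),1)$ has Jacobian $r^2|H|$. Integrate over $0<r<|H|^{-1/4}$.

Part (d) is the stationary set estimate of \cite{BGZZ}. The integral is a constant multiple of $\int e(s)h(s)\,ds$, where $h(s)=\mu(A\cap\{s\le z\cdot\zeta\le s+\frac12\})$. The function $h$ has $O(1)$ intervals of monotonicity, so this is $O(\sup h)$.

Part (e) is a Bernstein inequality of the type studied in \cite{RY}. By homogeneity it suffices to treat the compact analytic family $s\phi(c+Ay;a)-l(y)$, with $s$ and $l$ bounded. Rings of analytic germs are Noetherian. So near each point, for some $k_0$, the $y$-derivatives of order $k_0+1$ lie in the ideal generated by those of order at most $k_0$. Differentiating, the same holds for all higher derivatives. By compactness one $k_0$ works everywhere. Thus
\[
|\partial^\alpha\psi|\le C_\alpha\Psi,\qquad \Psi=\Big(\sum_{|\alpha'|\le k_0}|\partial^{\alpha'}\psi|^2\Big)^{1/2}.
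\]
In particular $|\nabla\Psi|\lesssim\Psi$, so $\Psi\sim\Psi(0)$ on $Q$. The van der Corput sublevel set estimate gives $|\{|\psi|\le\delta\Psi(0)\}|\lesssim\delta^{1/k_0}$, and (e) follows.
\end{proof}

\subsection{An inverse theorem}

In this subsection $A\preceq B$ means $A\le CM^CB$.

\begin{lemma}\label{L:inv}
Let $M\ge2$, $m=\mu(F)$, $|G|\ge m^{-2}$ and $|g|\le1_G$. If $\int_F|\hat g|\,d\mu\ge m|G|/M$, then there is an ellipsoid $O$ with $|O|\preceq m^{-2}$ and $|G\cap O|\succeq|G|$.
\end{lemma}

\begin{proof}
We first replace $F$ by a subanalytic set. The set $F_1\subset F$ where $|\hat g|\ge|G|/(2M)$ has measure at least $m/(2M)$. Call $\xi,\xi'$ \emph{adjacent} if $\Phi(\xi)-\Phi(\xi')$ lies in
\[
\Omega=\{|\widehat{1_G}|\ge|G|/(8M^2)\}.
\]
By Plancherel, $|\Omega|\preceq m^2$. By Cauchy--Schwarz in $L^2(G)$, any $\lceil8M^2\rceil$ points of $F_1$ contain an adjacent pair. By Ramsey's theorem, any $CM^6$ points contain four that are pairwise adjacent. So four random points of $(F_1,\mu)$ are pairwise adjacent with probability $\succeq1$.

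Next we use a change of variables in the spirit of \cite{Ch,Ob}. The map
\[
(\xi_0,\xi_1,\xi_2)\mapsto\big(\Phi(\xi_1)-\Phi(\xi_0),\,\Phi(\xi_2)-\Phi(\xi_0)\big)\in\R^6
\]
has Jacobian $J=|\det(\mathbf n(\xi_0),\mathbf n(\xi_1),\mathbf n(\xi_2))|$ with respect to $\mu^3$. The integral of $J$ over pairwise adjacent triples is therefore $\lesssim|\Omega|^2\preceq m^4$. By Markov's inequality, with probability $\succeq1$, all four triples from our four points have $J\preceq m$.

These determinants are almost surely nonzero, by Lemma \ref{L:tame}(c). By Cramer's rule, the triple with the largest determinant spans a centered parallelepiped containing the fourth conormal. By symmetry and Fubini's theorem, there is a centered parallelepiped $\Pi$ with $|\Pi|\preceq m$ such that $A=\{\mathbf n\in\Pi\}$ satisfies $\mu(A\cap F_1)\succeq m$. By Lemma \ref{L:tame}(c), $\mu(A)\preceq m$.

We now find the ellipsoid. We have $\int_A|\hat g|^2d\mu\succeq m|G|^2$. Expand the square and apply Lemma \ref{L:tame}(d). This gives a point $z'$ such that, for $z$ in a subset of $G$ of measure $\succeq|G|$, some set
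\[
A_z=A\cap\{|(z-z')\cdot\zeta-s_z|\le1\}
\]
has measure $\succeq m$.

Among any five points, the tetrahedron of largest volume has a fixed dilate containing all five. Choose five random points of $(A_z,\mu)$. With probability at least $1/5$, the dilated tetrahedron on the first four contains the fifth. So, with probability at least $1/10$, it contains a tenth of $A_z$. By Lemma \ref{L:tame}(a) its volume is then $\succeq m^2$.

Since $\mu(A)\preceq m$, Fubini's theorem gives a single tetrahedron $\zeta_0,\dots,\zeta_3$ of volume $\succeq m^2$ whose vertices lie in $A_z$ for a set of $z\in G$ of measure $\succeq|G|$. These $z$ satisfy $|(z-z')\cdot(\zeta_i-\zeta_0)|\le2$ for $i=1,2,3$. This confines them to a parallelepiped of volume $\preceq m^{-2}$.
\end{proof}

\subsection{The proof of Proposition \ref{P:rwt}}

\emph{Reduction to a sparse family.} Apply Lemma \ref{L:inv} repeatedly, each time deleting the ellipsoid from $G$. Stop when the remainder contributes at most $m|G|/M\le m^{1/3}|G|^{2/3}$. Until then the remainder has measure at least $|G|/M=m^{-2}$, so the lemma applies. We obtain $N\le M^C$ ellipsoids, which we enlarge to have a common volume $M^Cm^{-2}$.

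On ellipsoids we use the metric
\[
d(O,O')=\log\inf\{L\ge1:O\subset LO',\ O'\subset LO\},
\]
and we adapt Tao's sparse covering argument \cite{Ta} to it. Let $A$ be a large constant and put $r_j=(4A)^jC\log M$. For each of our ellipsoids there is $j\le1/\eps$ such that its $r_{j+1}$-ball contains at most $N^\eps$ times as many of them as its $r_j$-ball.

For a fixed $j$, choose among the ellipsoids with this index a maximal set of centers more than $2r_j$ apart. Order the centers by decreasing population of their $r_j$-balls. These balls are disjoint, so each center has at most $N^\eps$ earlier centers within distance $2Ar_j$. Greedy coloring splits the centers into $O(N^\eps)$ families with mutual distances above $2Ar_j$.

Put $L=e^{2r_j}$ and dilate each center by $L$. At the cost of a factor $O_\eps(M^{C\eps})$, we may now assume that $g=\sum_kg_k$, with at most $L$ terms. The $g_k$ are supported in disjoint sets $G_k\subset G\cap O_k$, where the ellipsoids $O_k$ have equal volumes and
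\[
M\le L\le M^{C_\eps},\qquad m^{-2}\le|O_k|\le L^4m^{-2},\qquad d(O_k,O_{k'})\ge(A-2)\log L\quad(k\ne k').
\]
Below, the exponents in $L^C$ do not depend on $A$ or $\eps$. Write $O_k=z_k+\Omega_k$, with $\Omega_k$ centered, and let $\Omega_k^*$ be its polar body.

\emph{Localizing in frequency.} Tile $\R^3$ by parallelepipeds comparable to $\Omega_k^*$. The squared suprema of $|\hat g_k|$ on the tiles sum to $O(|O_k||G|)\le L^C|G|^2$. So $|\hat g_k|$ reaches $L^{-3}|G|$ on at most $L^C$ tiles. Discard the other tiles. Also discard those with $\mu$-measure below $L^{-C'}m$, where $C'$ is large. The total error in $\int_F|\hat g|\,d\mu$ is $O(m|G|/L)$, which is acceptable.

By Lemma \ref{L:tame}(b), the remaining tiles lie in $O(1)$ translates $B$ of $L^C\Omega_k^*$, each with $\mu(B)\ge L^{-C}|B|^{1/2}$. We claim that for every $\delta>0$,
\begin{equation}\label{E:one}
\int_B|\hat g_k|^{3/2}d\mu\lesssim_\delta L^\delta|G_k| .
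\end{equation}

To see this, choose a rectangle $\omega\subset[-5,5]^2$ that contains the convex set $Q\cap\pi B$ and has at most twice its area. Choose an affine function $l$ and a height $h\sim|B|/|\pi B|$ with $|\zeta_3-l(\xi)|\le h$ on $B$. Change coordinates so that $\omega$ becomes $Q$ and the phase becomes $\psi=(\phi-l)/h$.

By Lemma \ref{L:tame}(a), $|\psi|\le1$ on a subset of $Q$ of measure at least $L^{-C}$. By Lemma \ref{L:tame}(e), $\|\psi\|_{C^r(Q)}\le C_rL^C$ for every $r$. In these coordinates $B$ contains a ball of radius $\sim1$, so $O_k$ lies in a ball of radius $L^C$. Divide $\psi$ by $C_rL^C$ and apply the dual form of Theorem \ref{T:loc}, with $R\lesssim_rL^C$. The $L^3$ estimate is affine invariant, so \eqref{E:one} follows.

\emph{Summing the pieces.} Cut the remaining tiles into $L^C$ parallelepipeds on which $|\hat g_k|$ varies by at most $\frac12L^{-3}|G|$. Keep those on which it reaches $L^{-3}|G|$, and sort them into $O(\log L)$ classes on which $|\hat g_k|\sim\lambda$. Fix $\lambda$. Let $Y_k$ be the union of that class, and put $h_k=\hat g_k1_{Y_k}$ and $y=\sum_k\mu(Y_k)$. By \eqref{E:one},
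\begin{equation}\label{E:y}
\lambda^{3/2}y\lesssim_\delta L^\delta|G| .
\end{equation}

For $k\ne k'$, expand $\hat g_k$ and $\hat g_{k'}$ and use parts (d) and (a) of Lemma \ref{L:tame}. This gives
\[
\Big|\int h_k\overline{h_{k'}}\,d\mu\Big|\le L^C|G|^2\sup\big|P\cap P'\cap\{|(z-z')\cdot\zeta-s|\le1\}\big|^{1/2}.
\]
The supremum is over the parallelepipeds $P\subset Y_k$ and $P'\subset Y_{k'}$, the points $z\in O_k$ and $z'\in O_{k'}$, and $s\in\R$.

If one of $\Omega_k,\Omega_{k'}$ is not inside the $L^{A/4}$-dilate of the other, then $|P\cap P'|\lesssim L^{-A/4}|\Omega_k^*|$. Otherwise the separation of $O_k$ and $O_{k'}$ forces $z-z'\notin\frac12L^{A/2}\Omega_k$. In that case the slab meets $P$ in volume $\lesssim L^{-A/2}|\Omega_k^*|$. Since $|\Omega_k^*|\lesssim m^2$, for $A$ large enough we get
\[
\Big\|\sum_kh_k\Big\|_{L^2(\mu)}^2\lesssim\lambda^2y+L^{-10}m|G|^2 .
\]
The $L^1(\mu)$ norm of the same sum is $O(\lambda y)$. Hence, by Cauchy--Schwarz and \eqref{E:y},
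\[
\int_F\Big|\sum_kh_k\Big|\,d\mu\lesssim\lambda\min\big(y,(my)^{1/2}\big)+L^{-5}m|G|\lesssim_\delta L^\delta m^{1/3}|G|^{2/3}.
\]
Sum over the $O(\log L)$ values of $\lambda$, and take $\delta$ so small that $L^\delta\le M^\eps$. This proves Proposition \ref{P:rwt}, and with it Theorems \ref{T:poly} and \ref{T:an}. Corollary \ref{C:stein} follows by covering $\Sigma$ with graphs, on which $\mu$ is comparable to area, and applying H\"older's inequality. \qed

\end{document}
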